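\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\PP{{\mathbb P}}
\newcommand\A{{\mathbb A}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\K{{\mathbb K}}
\newcommand\LL{{\mathbb L}}
\newcommand\E{{\mathbb E}}
\newcommand\CC{{\mathcal C}}
\newcommand\XX{{\mathcal X}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\RR{{\mathfrak R}}
\newcommand\norm{{\mathcal N}}
\newcommand\Mu{{\mathrm M}}
\newcommand\height{{\mathrm h}}
\newcommand\size{{\mathrm s}}
\newcommand\adeg{\mathop{\widehat{\mathrm{deg}}}}
\DeclareMathOperator\lcm{lcm}
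\DeclareMathOperator\Tr{Tr}

\begin{document}

\title{An Optimal Quantitative\\ Riemann Existence Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a covering of the projective line of degree~$n$ and genus~$g$, with algebraic branch points of height at most~$h$, has a plane model of height ${O\bigl((g+n)(h+1)+n^2\bigr)}$. In terms of the degree, the number of branch points and their height, this is best possible up to a constant factor. We also make the height and discriminant bounds of Bilu and Strambi polynomial, keeping the degrees of their model.
\end{abstract}

\section{Introduction}

Let ${S\to\PP^1(\C)}$ be a finite covering by a closed connected oriented surface, unramified outside a finite set~$\Mu$. By the \textsl{Riemann Existence Theorem}, it is isomorphic to the covering defined by a rational function~$x$ on an algebraic curve~$\CC$. The pair $(\CC,x)$ is unique up to isomorphism, and it is defined over~$\bar\Q$ if ${\Mu\subset\PP^1(\bar\Q)}$. In this case we call a \textsl{plane model} of the covering any irreducible ${f\in\bar\Q[X,Y]}$ such that ${f(x,y)=0}$ for some~$y$ with ${\bar\Q(\CC)=\bar\Q(x,y)}$.

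This article is about how small a plane model can be. Let ${n\ge2}$ be the degree of the covering and~$g$ the genus of~$S$, and put
$$
\K=\Q(\Mu),\qquad h=\max\{\height(\alpha):\alpha\in\Mu\},
$$
where~$\height$ is the logarithmic affine height. For a finite extension~$\LL$ of~$\K$, with relative discriminant $\mathcal D_{\LL/\K}$, write
$$
\partial_{\LL/\K}=\frac{\log\norm_{\K/\Q}\mathcal D_{\LL/\K}}{[\LL:\Q]}.
$$
Bilu and Strambi~\cite[Theorem~1.2]{BS10} found a number field ${\LL\supset\K}$ and a plane model ${f\in\LL[X,Y]}$ with ${\deg_Xf=g+1}$ and ${\deg_Yf=n}$ such that
$$
\height(f)\le\Lambda(h+1),\qquad [\LL:\K]\le\Lambda,\qquad \partial_{\LL/\K}\le\Lambda(h+1),
$$
where ${\Lambda=\bigl(2(g+1)n^2\bigr)^{10gn+12n}}$. They expected the true estimate to be polynomial in~$n$. Our first result confirms this for the height and the discriminant.

\begin{theorem}
\label{tfield}
In the above set-up, put
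$$
\Theta=(g+n)(h+1)+n^2.
$$
There exist a number field ${\LL\supset\K}$ and a plane model ${f\in\LL[X,Y]}$ of the covering with the following properties.
\begin{enumerate}
\item The degrees and the height of~$f$ satisfy
$$
\deg_Xf=g+1,\qquad \deg_Yf=n,\qquad \height(f)\le 6(g+2)\Theta .
$$
\item The degree and the discriminant of~$\LL$ satisfy
\begin{equation}
\label{efield}
[\LL:\K]\le n^{5g+4n},\qquad \partial_{\LL/\K}\le 11(g+n)^2(h+1).
\end{equation}
\end{enumerate}
\end{theorem}

If we allow a larger $X$-degree and do not restrict the field, the factor ${g+2}$ disappears.

\begin{theorem}
\label{tsmall}
The covering has a plane model ${f\in\bar\Q[X,Y]}$ with
$$
\deg_Xf\le 2g+1,\qquad \deg_Yf=n,\qquad \height(f)\le 18\,\Theta .
$$
\end{theorem}

This bound is optimal in the following sense. Define the \textsl{size} of a plane model by ${\size(f)=\height(f)+\log(1+\deg_Xf)}$. Consider all coverings of degree between~$2$ and~$n$ with at most~$\mu$ branch points, each of height at most~$h$. Let $\Psi(n,\mu,h)$ be the supremum, over these coverings, of the infimum of the sizes of their plane models. The infimum is taken over all models, of any $X$-degree and over any number field.

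\begin{theorem}
\label{topt}
There is an absolute constant ${c_0>0}$ such that
$$
c_0\,n(\mu h+n)\le\Psi(n,\mu,h)\le 19\,n(\mu h+n)
$$
for all ${n\ge2}$, ${\mu\ge3}$ and ${h\ge1}$. Moreover, for every sufficiently large even~$n$ there is a covering of degree~$n$, unramified outside $\{0,1,\infty\}$, all of whose plane models have size at least $n^2/400$.
\end{theorem}

The proof of the upper bounds goes as follows. We look for a function~$y$ with simple poles at points ${P_1,\ldots,P_m}$ lying over distinct roots of unity. Its residues must satisfy~$g$ linear equations, one for each holomorphic differential. At every place we attach a radius to each~$P_j$, and we bound these radii, on average over a fiber, in terms of the ramification. Bost's lower bound for the Faltings height and the absolute Siegel lemma then give a small vector of residues, and the maximum principle bounds~$y$ in terms of its residues. For the lower bounds we use double coverings of the line composed with polynomials. The term~$n^2$ comes from a parity obstruction, present at the primes between $n/4$ and $n/2$.

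The closest earlier work besides~\cite{BS10} is that of Javanpeykar~\cite{Ja14}, who proved a conjecture of Edixhoven, de Jong and Schepers~\cite{EJS10}. He bounds the Arakelov invariants of~$\CC$ polynomially in~$n$, but his estimates are exponential in~$h$. We borrow from him the idea of controlling wild primes through the different; see Section~\ref{sjav}. We know of no published bound for a plane model that is both polynomial in~$n$ and linear in~$h$.

Two questions are not settled here. We do not know whether the height bound of Theorem~\ref{tsmall} can be reached with ${\deg_Xf=g+1}$, or over a field satisfying~(\ref{efield}). Also, Theorem~\ref{topt} concerns the worst covering with given $n$,~$\mu$ and~$h$; we do not claim that Theorem~\ref{tsmall} is sharp when~$g$ is small compared with~$n$.

Sections~\ref{sheights} and~\ref{spoles} contain auxiliary material. Theorems~\ref{tfield} and~\ref{tsmall} are proved in Sections~\ref{slaunch}--\ref{sfield}, and Theorem~\ref{topt} in Sections~\ref{sdouble}--\ref{sopt}.

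\subsection{Notation and Conventions}

For a place~$v$ of a number field~$\E$, the absolute value $|\cdot|_v$ extends a standard absolute value of~$\Q$. We put ${d_v=[\E_v:\Q_v]/[\E:\Q]}$, and~$\C_v$ is the completion of an algebraic closure of~$\E_v$. Sums weighted by~$d_v$ do not change when~$\E$ is enlarged. Sums over the roots of a polynomial count multiplicities. We set ${\height(\infty)=0}$.

We use the estimates of Rosser and Schoenfeld~\cite{RS62}:
\begin{equation}
\label{echeb}
\log\lcm(1,\ldots,n)\le1.04\,n,\qquad \pi(n)\le 1.26\,n/\log n\qquad(n\ge2).
\end{equation}

\section{Heights and Hermitian Bundles}
\label{sheights}

\subsection{Heights of Polynomials}

For a non-zero polynomial~$f$ over~$\E$, let $|f|_v$ be the largest $v$-adic absolute value of a coefficient. Let $\|f\|_v$ be $|f|_v$ if~$v$ is finite, and the sum of the absolute values of the coefficients if~$v$ is infinite. We put
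$$
\height(f)=\sum_vd_v\log^+|f|_v,\qquad \height_1(f)=\sum_vd_v\log\|f\|_v .
$$
The second height does not change when~$f$ is multiplied by a constant. For a plane model of a covering of degree~$n$ we clearly have
\begin{equation}
\label{ehone}
\height_1(f)\le\size(f)+\log(n+1).
\end{equation}
For a non-zero polynomial~$Q$ in one variable, let $M_v(Q)$ be its Mahler measure if~$v$ is infinite, and $|Q|_v$ if~$v$ is finite. Then ${M_v(Q)\le\|Q\|_v}$ and
\begin{equation}
\label{emahler}
\sum_vd_v\log M_v(Q)=\sum_{Q(\gamma)=0}\height(\gamma).
\end{equation}

\subsection{Small Vectors}

A \textsl{Hermitian bundle} over~$\E$ is a finite-dimensional $\E$-vector space~$V$ with Hermitian norms at the infinite places and an $\OO_\E$-lattice, which defines norms at the finite places. For a basis ${e_1,\ldots,e_s}$ of~$V$ and a non-zero ${c\in V\otimes\bar\Q}$ we put
$$
\adeg V=-\sum_vd_v\log\|e_1\wedge\cdots\wedge e_s\|_v,\qquad \height_V(c)=\sum_vd_v\log\|c\|_v .
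$$
The degree is additive in exact sequences and changes sign under duality. If a linear bijection ${V\to V'}$ has norm at most~$1$ at every place, then ${\adeg V\le\adeg V'}$.

We need two known results. The first is Zhang's absolute Siegel lemma~\cite[Theorem~5.2]{Zh95}, in the form given in~\cite[Section~3]{GR13}.

\begin{lemma}
\label{lzhang}
If ${\dim V=s\ge1}$, then some non-zero ${c\in V\otimes\bar\Q}$ satisfies
$$
\height_V(c)\le-\frac{\adeg V}{s}+\frac12\log s .
$$
\end{lemma}

Let now~$\XX$ be a regular semistable model over~$\OO_\E$ of a curve~$\CC$ of genus~$g$, and let~$\omega$ be its relative dualizing sheaf. The \textsl{Hodge bundle}~$\EE$ is the space $H^0(\CC,\Omega^1)$ with the lattice $H^0(\XX,\omega)$ and the norms ${\|\eta\|^2=\frac i2\int\eta\wedge\bar\eta}$. The lattice is the same as for the minimal regular model, so that $\adeg\EE$ is the stable Faltings height of~$\CC$. The following bound is due to Bost; see~\cite[Corollaire~8.4]{GR14}, and~\cite[Lemma~2.4.4]{Ja14} for this normalization.

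\begin{lemma}
\label{lbost}
We have ${\adeg\EE\ge-g\log(2\pi)\ge-2g}$.
\end{lemma}

\begin{proposition}
\label{pkernel}
Let~$T$ be a Hermitian bundle of dimension ${m>g}$, and let ${\Phi:T\to\EE^\vee}$ be a linear surjection of norm at most~$1$ at every place. Then some non-zero ${c\in(\ker\Phi)\otimes\bar\Q}$ satisfies
$$
\height_T(c)\le\frac{2g-\adeg T}{m-g}+\frac12\log(m-g).
$$
\end{proposition}

\begin{proof}
We have ${\adeg(T/\ker\Phi)\le\adeg\EE^\vee\le2g}$, so ${\adeg\ker\Phi\ge\adeg T-2g}$. Now apply Lemma~\ref{lzhang} to $\ker\Phi$.
\end{proof}

\section{Functions with Simple Poles}
\label{spoles}

The two lemmas of this section bound a function, up to an additive constant, in terms of its principal parts.

\begin{lemma}
\label{lmaxfin}
Let~$\XX$ be a proper semistable curve over a discrete valuation ring~$\OO$, with smooth geometrically connected generic fiber~$\CC$. Let ${P_1,\ldots,P_m}$ be distinct sections through the smooth locus, and let~$t_j$ be a local equation of~$P_j$ at its closed point. Let~$y$ be a rational function on~$\CC$, regular outside the~$P_j$, with principal part $a_j/t_j$ at~$P_j$, where ${a_j\in\OO}$. Then there is a constant~$b$ such that
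$$
y-b\in H^0\bigl(\XX,\OO_\XX(P_1+\cdots+P_m)\bigr).
$$
\end{lemma}

\begin{proof}
Put ${D=P_1+\cdots+P_m}$. Each $a_j/t_j$ defines a global section of $\OO_\XX(P_j)/\OO_\XX$. Let~$\sigma$ be the sum of their images in $\OO_\XX(D)/\OO_\XX$. The class of~$\sigma$ in $H^1(\XX,\OO_\XX)$ is torsion, because~$y$ lifts~$\sigma$ on the generic fiber. But $H^1(\XX,\OO_\XX)$ is torsion-free, since the special fiber is geometrically reduced and connected. Hence~$\sigma$ lifts to a section~$y'$ of $\OO_\XX(D)$. The function ${y-y'}$ has no poles on~$\CC$, so it is constant.
\end{proof}

\begin{lemma}
\label{lmaxinf}
Let ${U_1,\ldots,U_m}$ be disjoint open subsets of a compact connected Riemann surface, and let~$t_j$ map~$U_j$ biholomorphically onto the unit disc. Let~$y$ be a meromorphic function, holomorphic outside the centers ${t_j=0}$, such that ${y_j=y-a_j/t_j}$ is holomorphic on~$U_j$. If ${|a_j|\le A}$ for all~$j$, then
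$$
|y(Q)-y(Q')|\le18m^2A\qquad\text{for all}\quad Q,Q'\notin U_1\cup\cdots\cup U_m .
$$
\end{lemma}

\begin{proof}
We may assume that~$y$ is not constant. Put ${\varepsilon=1/(4m)}$. The complement~$Z$ of the discs ${|t_j|<\varepsilon}$ is compact and connected. Let~$\lambda$ be the diameter of $y(Z)$, and~$\lambda_j$ the diameter of the image of the circle ${|t_j|=\varepsilon}$.

Since~$y$ is an open map, the images of these circles cover the boundary of $y(Z)$. Any straight line that meets $y(Z)$ meets its boundary. Hence every orthogonal projection of $y(Z)$ to a line, which is an interval, is covered by~$m$ intervals of lengths at most ${\lambda_1,\ldots,\lambda_m}$. Thus ${\lambda\le\lambda_1+\cdots+\lambda_m}$.

For ${\varepsilon\le r<1}$, two values of~$y_j$ on the circle ${|t_j|=r}$ differ by at most ${\lambda+2A/r}$. By the maximum principle, two values of~$y_j$ on~$U_j$ differ by at most ${\lambda+2A}$. The Schwarz lemma now shows that on ${|t_j|=\varepsilon}$ the function~$y_j$ stays within ${\varepsilon(\lambda+2A)}$ of its value at the center. Therefore ${\lambda_j\le2A/\varepsilon+2\varepsilon(\lambda+2A)}$. Summing over~$j$, we get ${\lambda\le8m^2A+\lambda/2+A}$, whence ${\lambda\le18m^2A}$.
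\end{proof}

\section{Launching the Proof of Theorems~\ref{tfield} and~\ref{tsmall}}
\label{slaunch}

We prove the two theorems together. Fix an integer~$m$ with ${g+1\le m\le2g+1}$, and put
$$
N=g+n,\qquad \ell=2N^2 .
$$
We shall construct a plane model with ${\deg_Xf\le m}$ and
\begin{equation}
\label{egoal}
\height(f)\le6\Bigl(1+\frac m{m-g}\Bigr)\Theta .
\end{equation}
Theorem~\ref{tsmall} is the case ${m=2g+1}$, and Theorem~\ref{tfield} will come from ${m=g+1}$. In the numerical estimates we use
\begin{equation}
\label{elog}
n\log N\le g+n\log n\le g+0.37\,n^2 .
\end{equation}

For ${\alpha\in\PP^1}$ let ${e(\alpha)=n-\#x^{-1}(\alpha)}$ be the total ramification over~$\alpha$. By the Riemann--Hurwitz formula,
\begin{equation}
\label{erh}
\sum_\alpha e(\alpha)=2N-2 .
\end{equation}
Call an $\ell$-th root of unity \textsl{admissible} if it is not a branch point.

Choose a number field~$\E$ over which~$\CC$, the function~$x$, the ramified points of~$\CC$ and all points above the $\ell$-th roots of unity are defined. After enlarging~$\E$, there is a regular semistable model~$\XX$ of~$\CC$ over~$\OO_\E$ such that~$x$ extends to a morphism ${x:\XX\to\PP^1_{\OO_\E}}$ and
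\begin{equation}
\label{enef}
\omega\cdot\Gamma\ge0\quad\text{for every vertical curve~$\Gamma$ contracted by~$x$.}
\end{equation}
Indeed, after a finite extension the normalization of $\PP^1_{\OO_\E}$ in $\E(\CC)$ is dominated by a semistable model on which~$\omega$ has positive degree on every contracted curve. This is Liu's stable hull~\cite[Theorem~2.3 and Proposition~2.14]{Li06}. Its minimal desingularization is again semistable, and only adds curves on which~$\omega$ has degree~$0$.

We identify a point of $\CC(\E)$ with the corresponding section of~$\XX$. As~$\XX$ is regular, this section lies in the smooth locus, where ${\omega=\Omega^1}$.

\section{The Radii}
\label{sradii}

Let~$\zeta$ be admissible and let ${x(P)=\zeta}$. For every place~$v$ of~$\E$ we define a \textsl{radius} ${r_v(P)\in(0,1]}$.

If~$v$ is finite, let~$t$ be a local equation of the section~$P$ at its closed point above~$v$, and put
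$$
r_v(P)=\Bigl|\frac{dx}{dt}(P)\Bigr|_v .
$$
This does not depend on~$t$, and it equals~$1$ for almost all~$v$.

If~$v$ is infinite, let $r_v(P)$ be the largest ${r\le1/\ell}$ such that~$x$ maps an open neighborhood of~$P$ in $\CC(\C_v)$ biholomorphically onto the disc ${|X-\zeta|_v<r}$. We denote this neighborhood by $U_v(P)$. Distinct $\ell$-th roots of unity are at distance at least $4/\ell$, so the sets $U_v(P)$ lying over different~$\zeta$ are disjoint.

\begin{lemma}
\label{lfin}
For finite~$v$ we have
$$
\sum_{x(P)=\zeta}\log\frac1{r_v(P)}\le\sum_{\alpha\ne\infty}e(\alpha)\log^+\frac1{|\zeta-\alpha|_v}+n\log\frac1{|\lcm(1,\ldots,n)|_v}.
$$
\end{lemma}

\begin{proof}
We work over the ring of integers~$\OO$ of the completed maximal unramified extension of~$\E_v$, with a uniformizer~$\varpi$. Put ${u=-\log|\varpi|_v}$. Let~$\RR$ be the divisor of the natural map ${x^*\omega_{\PP^1}\to\omega}$. Then
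$$
\RR=\sum_Q(e_Q-1)Q+\sum_\Gamma a_\Gamma\Gamma ,
$$
where~$e_Q$ is the ramification index at~$Q$ and~$\Gamma$ runs over the components of the special fiber. By definition, ${u\,(P\cdot\RR)=-\log r_v(P)}$.

Write ${x^*(\zeta)=\sum_{x(P)=\zeta}P+W}$, where~$W$ is effective and contracted by~$x$. By~(\ref{enef}) we have ${W\cdot\RR=W\cdot\omega\ge0}$. Hence the left-hand side in the lemma is at most
$$
u\,\bigl(x^*(\zeta)\cdot\RR\bigr)=\sum_{\alpha\ne\infty}e(\alpha)\log^+\frac1{|\zeta-\alpha|_v}+u\sum_\Gamma a_\Gamma n_\Gamma .
$$
Here~$n_\Gamma$ is the degree of~$x$ on~$\Gamma$, and ${\sum n_\Gamma=n}$ because the special fiber is reduced.

Suppose that ${n_\Gamma>0}$. Choose a closed point of~$\Gamma$ at which the special fiber is smooth and ${x\ne\infty}$. The completed local ring at this point is $\OO[[t]]$, and in it ${x=\sum_i b_it^i}$. Let~$d$ be the least positive index such that~$b_d$ is a unit. It is a ramification index of ${\Gamma\to\PP^1}$, so ${d\le n}$. The series $dx/dt$ is divisible by $\varpi^{a_\Gamma}$ and has~$db_d$ among its coefficients. Therefore
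$$
u\,a_\Gamma\le-\log|d|_v\le-\log|\lcm(1,\ldots,n)|_v,
$$
and the lemma follows.
\end{proof}

\begin{lemma}
\label{linf}
For infinite~$v$ we have
$$
\sum_{x(P)=\zeta}\log\frac1{r_v(P)}\le2\sum_{\alpha\ne\infty}e(\alpha)\log^+\frac1{|\zeta-\alpha|_v}+n\log\ell .
$$
\end{lemma}

\begin{proof}
Let ${0<r\le1/\ell}$, and consider a connected component of the preimage of the disc ${|X-\zeta|_v<r}$, of degree~$d$ over the disc. If ${d=1}$, then its point above~$\zeta$ has radius at least~$r$. If ${d\ge2}$, then its total ramification is at least ${d-1\ge d/2}$, because its Euler characteristic is at most~$1$. Hence
$$
\#\{P: x(P)=\zeta,\ r_v(P)<r\}\le2\sum_{|\zeta-\alpha|_v<r}e(\alpha).
$$
It remains to integrate this against $dr/r$ over $(0,1/\ell]$.
\end{proof}

Put ${\rho(P)=-\sum_vd_v\log r_v(P)}$.

\begin{corollary}
\label{crho}
Above every admissible~$\zeta$ there is a point~$P$ with ${\rho(P)\le5\Theta/n}$.
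\end{corollary}

\begin{proof}
For a finite branch point~$\alpha$ we have ${\height\bigl(1/(\zeta-\alpha)\bigr)\le h+\log2}$. The two lemmas, together with~(\ref{echeb}),~(\ref{elog}) and~(\ref{erh}), give
\begin{align*}
\sum_{x(P)=\zeta}\rho(P)&\le4N(h+\log2)+1.04\,n^2+n\log(2N^2)\\
&\le4Nh+4.8\,N+1.8\,n^2\le5\Theta .
\end{align*}
The sum has~$n$ terms.
\end{proof}

\section{The Poles and the Residues}
\label{sres}

Above each admissible~$\zeta$ select one point as in Corollary~\ref{crho}. This gives at least ${\ell-2N+2>2g^2+2g+1}$ points, from which we choose ${P_1,\ldots,P_m}$.

For ${j=1,\ldots,g}$ take a non-zero holomorphic differential vanishing at ${P_1,\ldots,P_{j-1}}$, and choose~$P_j$ outside its ${2g-2}$ zeros. Then $H^0(\CC,\Omega^1)$ has a basis ${\eta_1,\ldots,\eta_g}$ such that, for ${i,j\le g}$, the differential~$\eta_i$ vanishes at~$P_j$ if and only if ${i\ne j}$. Choose~$P_{g+1}$ different from ${P_1,\ldots,P_g}$ and from the zeros of the~$\eta_i$; this excludes at most $2g^2$ points. Choose the remaining points arbitrarily, all distinct. The roots of unity ${\zeta_j=x(P_j)}$ are then pairwise distinct.

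Let~$T$ be the space~$\E^m$ with the norms
$$
\|c\|_v=\max_j\frac{|c_j|_v}{r_v(P_j)}\quad(v\nmid\infty),\qquad
\|c\|_v^2=\sum_j\frac{|c_j|_v^2}{r_v(P_j)^2}\quad(v\mid\infty).
$$
It is a Hermitian bundle, and ${-\adeg T=\sum_j\rho(P_j)\le5m\Theta/n}$. Define ${\Phi:T\to\EE^\vee}$ by
$$
\Phi(c)(\eta)=\sum_{j=1}^mc_j\,\frac\eta{dx}(P_j).
$$
This map is surjective by the choice of ${P_1,\ldots,P_g}$.

\begin{lemma}
\label{lphi}
The map~$\Phi$ has norm at most~$1$ at every place.
\end{lemma}

\begin{proof}
If~$v$ is finite and ${\|\eta\|_v\le1}$, then $(\eta/dt)(P_j)$ is $v$-integral for a local equation~$t$ of~$P_j$. Hence ${r_v(P_j)\,|(\eta/dx)(P_j)|_v\le1}$, as required.

If~$v$ is infinite, the mean value inequality on the disjoint discs $U_v(P_j)$ gives
$$
\pi\sum_jr_v(P_j)^2\Bigl|\frac\eta{dx}(P_j)\Bigr|_v^2\le\sum_j\frac i2\int_{U_v(P_j)}\eta\wedge\bar\eta\le\|\eta\|_v^2 ,
$$
and we conclude by the Cauchy--Schwarz inequality.
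\end{proof}

Proposition~\ref{pkernel} now yields a non-zero ${c\in\bar\Q^m}$ with ${\Phi(c)=0}$ and
\begin{equation}
\label{ehc}
n\,\height_T(c)\le\frac{5m\Theta+2gn}{m-g}+\frac n2\log(m-g)\le\frac{6m}{m-g}\,\Theta+\frac n2\log N .
\end{equation}
We scale~$c$ so that its first non-zero coordinate is~$1$. Since all radii are at most~$1$, we then have
\begin{equation}
\label{ege}
\|c\|_v\ge\max_j|c_j|_v\ge1\qquad\text{for all~$v$.}
\end{equation}
If ${m=g+1}$, then~$c$ is unique and all its coordinates are non-zero. Indeed, the equation ${\Phi(c)(\eta_i)=0}$ says that~$c_i$ is a non-zero multiple of~$c_{g+1}$.

\section{Function~$y$ and Polynomial~$f$}
\label{sfunction}

The condition ${\Phi(c)=0}$ is the classical residue condition for the existence of a function ${y\in\bar\Q(\CC)}$ with principal part ${c_j/(x-\zeta_j)}$ at~$P_j$, for ${j=1,\ldots,m}$, and no other poles. We fix the additive constant by requiring that the trace of~$y$ to $\bar\Q(x)$ vanish at infinity. Then
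\begin{equation}
\label{etrace}
\Tr y=\sum_{j=1}^m\frac{c_j}{x-\zeta_j}.
\end{equation}
Let $\chi(x,Y)$ be the characteristic polynomial of~$y$ over $\bar\Q(x)$. Put
$$
J=\{j:c_j\ne0\},\qquad f(X,Y)=\chi(X,Y)\prod_{j\in J}(X-\zeta_j).
$$

\begin{proposition}
The function~$f$ is a polynomial and a plane model of our covering, with ${\deg_Yf=n}$ and ${\deg_Xf=\#J}$. In particular, ${\deg_Xf\le m}$, with equality if ${m=g+1}$.
\end{proposition}

\begin{proof}
For ${j\in J}$, exactly one of the~$n$ Laurent expansions of~$y$ at~$\zeta_j$ has a pole, and this pole is simple. Thus~$\chi$ has a simple root. Being a power of the minimal polynomial of~$y$, it is irreducible, and ${\bar\Q(\CC)=\bar\Q(x,y)}$. (This is a variant of~\cite[Lemma~4.1]{BS10}.)

The coefficients of~$\chi$ have at most simple poles at the points~$\zeta_j$ with ${j\in J}$, and no other poles on~$\PP^1$. Hence~$f$ is a polynomial of $X$-degree~$\#J$. By~(\ref{etrace}) it is not divisible by any ${X-\zeta_j}$, so it is irreducible.
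\end{proof}

\section{The Height of~$f$}
\label{sheightf}

Let~$v$ be a place of the field ${\E'=\E(c_1,\ldots,c_m)}$, over which~$y$ and~$f$ are defined. The radii at~$v$ are those at the place of~$\E$ below it.

Suppose first that~$v$ is finite. Let~$\OO$ be the ring of integers of~$\E'_v$, and choose ${\kappa\in\E'_v}$ with ${|\kappa|_v=\|c\|_v}$. In a local equation~$t_j$ of~$P_j$, the principal part of $y/\kappa$ is $a_j/t_j$, where ${|a_j|_v=|c_j/\kappa|_v/r_v(P_j)\le1}$. Lemma~\ref{lmaxfin}, applied to ${\XX\otimes\OO}$, gives a constant~$b$ such that
$$
\kappa^{-1}(y-b)\prod_{j=1}^m(x-\zeta_j)
$$
is regular on $x^{-1}(\A^1_\OO)$. This scheme is proper over~$\A^1_\OO$, so the displayed function is integral over $\OO[x]$.

Extend the Gauss absolute value of $\E'_v(x)$ to an algebraic closure. Since ${|x-\zeta_j|=1}$, all conjugates of ${y-b}$ have absolute value at most $\|c\|_v$. The same bound then holds for ${\Tr y-nb}$. It also holds for $\Tr y$, by~(\ref{ege}) and~(\ref{etrace}), and hence for~$nb$. So all conjugates of~$y$ have absolute value at most ${\|c\|_v/|n|_v}$, and
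\begin{equation}
\label{effin}
|f|_v\le\bigl(\|c\|_v/|n|_v\bigr)^n .
\end{equation}

Suppose now that~$v$ is infinite. We apply Lemma~\ref{lmaxinf} with ${U_j=U_v(P_j)}$, ${t_j=(x-\zeta_j)/r_v(P_j)}$ and ${A=\|c\|_v}$. The fibers over~$\infty$ and over the circle ${|X|_v=2}$ lie outside the sets~$U_j$. By~(\ref{etrace}), the mean of~$y$ over the fiber at~$\infty$, counted with multiplicities, is~$0$. Hence ${|y|_v\le18m^2\|c\|_v}$ above the circle ${|X|_v=2}$. Cauchy's inequalities on the torus ${|X|_v=2}$, ${|Y|_v=1}$ now give
\begin{equation}
\label{efinf}
|f|_v\le3^m\bigl(19m^2\|c\|_v\bigr)^n .
\end{equation}

By~(\ref{ege}), the right-hand sides of~(\ref{effin}) and~(\ref{efinf}) are at least~$1$. Summing over~$v$ and using~(\ref{ehc}), ${m\le2N}$ and~(\ref{elog}), we find
\begin{align*}
\height(f)&\le n\,\height_T(c)+n\log n+n\log(19m^2)+m\log3\\
&\le\frac{6m}{m-g}\,\Theta+\frac72\,n\log N+n\log76+(2g+1)\log3\\
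&\le\frac{6m}{m-g}\,\Theta+5.7\,g+4.9\,n+1.3\,n^2 .
\end{align*}
This implies~(\ref{egoal}). Theorem~\ref{tsmall} is proved, and so is the first part of Theorem~\ref{tfield}.

\section{The Field~$\LL$}
\label{sfield}

In this section ${m=g+1}$. Let~$\K'$ be generated over~$\K$ by the $\ell$-th roots of unity. Consider the tuples ${(\CC',x',P_1',\ldots,P_m')}$ over~$\bar\Q$, where ${x':\CC'\to\PP^1}$ is a covering of degree~$n$ with the same numbers $e(\alpha)$ as ours, and ${x'(P_j')=\zeta_j}$. The absolute Galois group of~$\K'$ acts on the set~$\mathcal S$ of their isomorphism classes. Let~$\LL$ be the fixed field of the stabilizer of the class of ${(\CC,x,P_1,\ldots,P_m)}$. This class determines~$c$, hence~$y$, hence~$f$. Therefore ${f\in\LL[X,Y]}$.

The monodromy around~$\alpha$ is a product of $e(\alpha)$ transpositions. By~(\ref{erh}) and the uniqueness in the Riemann Existence Theorem,
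$$
[\LL:\K']\le\#\mathcal S\le n^{g+1}\binom n2^{2N-2}.
$$
Since ${[\K':\K]\le N^2\le2^{2N-2}}$, we obtain ${[\LL:\K]\le n^{5g+4n}}$.

Let~$\Sigma$ consist of the branch points and of ${\zeta_1,\ldots,\zeta_m}$. Then ${3\le\#\Sigma\le3N}$. The next lemma is of a well-known kind; compare Beckmann~\cite{Be89}.

\begin{lemma}
\label{ltame}
Let~$v$ be a place of~$\K'$ above a prime ${p>n}$. Then $\LL/\K'$ is at most tamely ramified at~$v$. It is unramified at~$v$ if the points of~$\Sigma$ are pairwise distinct modulo~$v$.
\end{lemma}

\begin{proof}
Let~$B$ be the moduli scheme over $\Z[1/n!]$ of projective lines with distinct points labelled by~$\Sigma$. The coverings of degree~$n$ that are \'etale outside the marked points form a stack which is proper and \'etale over~$B$; see \cite[Expos\'e~XIII]{SGA1} and~\cite{ACV03,RW06}. Restrict to the connected coverings that are \'etale over the points labelled ${\zeta_1,\ldots,\zeta_m}$, and add the choice of a point above each of them. The resulting objects have no non-trivial automorphisms, so they are parametrized by a finite \'etale $B$-scheme~$\mathcal H$. The set~$\mathcal S$ is a Galois-stable subset of the fiber of~$\mathcal H$ over ${[\Sigma]\in B(\K')}$.

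If the points of~$\Sigma$ are distinct modulo~$v$, then $[\Sigma]$ extends to an $\OO_v$-point of~$B$, and this fiber is unramified at~$v$.

In general, $[\Sigma]$ extends to an $\OO_v$-point of the moduli scheme of stable pointed curves of genus~$0$. That scheme is smooth and proper over $\Z[1/n!]$, and its boundary is a relative normal crossings divisor~\cite{Kn83}. The generic points of the boundary have characteristic~$0$, so~$\mathcal H$ is tamely ramified along it. By Abhyankar's lemma \cite[Expos\'e~XIII, 5.2 and~5.3]{SGA1}, over the strict henselization at the closed point of our section, $\mathcal H$ is trivialized by extracting roots, of orders prime to~$p$, of the local equations of the boundary. Hence the fiber over $[\Sigma]$ splits over a tamely ramified extension of~$\K'_v$.
\end{proof}

At a place~$w$ of~$\LL$ with ramification index~$e_w$ over~$\K'$, the different has order at most ${e_w-1+\mathrm{ord}_w(e_w)}$; see~\cite[Chapter~III, \S6]{Se79}. By Lemma~\ref{ltame}, the last term vanishes above the primes ${p>n}$. Therefore
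$$
\partial_{\LL/\K'}\le\sum_{v\text{ ramified}}\frac{\log\norm v}{[\K':\Q]}+\pi(n)\log[\LL:\K'],
$$
where $\norm v$ is the order of the residue field. The places above the primes ${p\le n}$ contribute at most $1.04\,n$ to the sum. The places at which two given points ${\alpha,\alpha'\in\Sigma}$ become equal contribute at most ${\height(\alpha)+\height(\alpha')+\log2}$, by the product formula. Finally, ${\partial_{\LL/\K}=\partial_{\LL/\K'}+\partial_{\K'/\K}}$ and ${\partial_{\K'/\K}\le\log\ell}$. Using~(\ref{echeb}), we obtain
$$
\partial_{\LL/\K}\le\log(2N^2)+1.04\,n+\frac92N^2(2h+\log2)+6.3\,nN\le11N^2(h+1).
$$
This completes the proof of Theorem~\ref{tfield}. \qed

\section{Plane Models of Double Coverings}
\label{sdouble}

We turn to lower bounds. Let ${\phi\in\bar\Q[U]}$ be of degree ${k\ge1}$, and let ${F\in\bar\Q[U]}$ be non-constant with simple roots. Consider the curve and the function
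\begin{equation}
\label{edouble}
\CC:\ w^2=F(u),\qquad x=\phi(u).
\end{equation}
This covering has degree~$2k$. It can ramify only over~$\infty$, over the critical values of~$\phi$, and over the values of~$\phi$ at the roots of~$F$.

Let~$f$ be any plane model of it, with the corresponding function~$y$. Since ${y\notin\bar\Q(u)}$, we have
$$
A_2(u)y^2+A_1(u)y+A_0(u)=0
$$
with polynomials $A_0,A_1,A_2$ having no common root, and
$$
\Delta:=A_1^2-4A_0A_2=FG^2
$$
for a non-zero polynomial~$G$. For ${Q\in\bar\Q[U]}$ put ${Q^\phi(X)=\prod_{\phi(U)=X}Q(U)}$. This is a polynomial whose roots are the images under~$\phi$ of the roots of~$Q$. After multiplying~$f$ by a constant, we have
\begin{equation}
\label{enorm}
f(X,Y)=\prod_{\phi(U)=X}\bigl(A_2(U)Y^2+A_1(U)Y+A_0(U)\bigr).
\end{equation}
Indeed, the right-hand side is a polynomial of $Y$-degree~$2k$, it vanishes at $(x,y)$, and it has no non-constant factor in $\bar\Q[X]$.

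Let~$\E$ be a number field containing the coefficients of all these polynomials. For a finite place~$v$, let~$\Xi_v$ be the finite set of absolute values on $\C_v(u)$ that extend the Gauss absolute value of $\C_v(x)$. For ${\xi\in\Xi_v}$ put
$$
\delta(\xi)=2\log\max_i|A_i|_\xi-\log|\Delta|_\xi\ge0 .
$$

\begin{lemma}
\label{ldouble}
We have
$$
\sum_{\Delta(\gamma)=0}\height\bigl(\phi(\gamma)\bigr)+\sum_{v\nmid\infty}d_v\sum_{\xi\in\Xi_v}\delta(\xi)\le2\height_1(f)+k\log4 .
$$
\end{lemma}

\begin{proof}
Let~$v$ be finite. Extend the Gauss absolute value to an algebraic closure of $\C_v(x)$. Each of the~$k$ roots of ${\phi(U)=x}$ defines an element of~$\Xi_v$, and every element arises in this way. Gauss's lemma, applied to~(\ref{enorm}), gives
$$
2\log\|f\|_v-\log M_v(\Delta^\phi)\ge\sum_{\xi\in\Xi_v}\delta(\xi).
$$

Let~$v$ be infinite. The discriminant of a quadratic polynomial is bounded by~$4$ times the square of its Mahler measure. Hence for ${|X|_v=1}$ we have
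$$
|\Delta^\phi(X)|_v\le4^kM_v\bigl(f(X,\cdot)\bigr)^2\le4^k\|f\|_v^2,
$$
and so ${2\log\|f\|_v-\log M_v(\Delta^\phi)\ge-k\log4}$. We now sum over~$v$ and use~(\ref{emahler}).
\end{proof}

\begin{corollary}
\label{ckummer}
Let ${\alpha_1,\ldots,\alpha_{\mu-2}}$ be distinct non-zero algebraic numbers, where ${\mu\ge3}$, and let ${k\ge1}$. There is a covering of degree~$2k$, unramified outside $\{0,\infty,\alpha_1,\ldots,\alpha_{\mu-2}\}$, all of whose plane models satisfy
$$
\height_1(f)\ge\frac k2\sum_i\height(\alpha_i)-k\log2 .
$$
\end{corollary}

\begin{proof}
Apply Lemma~\ref{ldouble} with ${\phi=U^k}$ and ${F=\prod_i(U^k-\alpha_i)}$.
\end{proof}

\section{Coverings with Three Branch Points}
\label{sbelyi}

\begin{proposition}
\label{pbelyi}
For every ${k\ge10}$ there is a covering of degree~$2k$, unramified outside $\{0,1,\infty\}$, all of whose plane models satisfy
$$
\height_1(f)\ge\frac1{32}\sum_{k/2<p\le k-2}p\log p-\frac k2\log2,
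$$
where the sum is over primes.
\end{proposition}

For ${k\ge10}$ the sum is not empty, by the classical refinements of Bertrand's postulate. In fact we only need large~$k$. The proof occupies the rest of this section.

\subsection{The Polynomial~$\phi$}

Put ${a=\lfloor k/2\rfloor}$ and ${b=k-1-a\le a}$, and let
\begin{align*}
\phi(U)&=\frac{k!}{a!\,b!}\int_0^Ut^a(1-t)^b\,dt\\
&=\sum_{j=a+1}^k\frac{(-1)^{j-a-1}\,k!}{a!\,(j-a-1)!\,(k-j)!}\,\frac{U^j}j .
\end{align*}
Its critical values are ${\phi(0)=0}$ and ${\phi(1)=1}$, and its non-zero roots are simple. Let~$\E$ contain these roots, and let~$\mathcal V$ be the set of places of~$\E$ above the primes~$p$ with ${k/2<p\le k-2}$. For ${v\in\mathcal V}$ above~$p$ put
$$
q_v=k-p,\qquad r=p^{1/q_v},\qquad \tau_v=p\log r=\frac{p\log p}{q_v}.
$$
Note that ${2\le q_v<p}$.

The coefficient of~$U^p$ in~$\phi$ is a $p$-adic unit, and all the other non-zero coefficients have absolute value $1/p$. Take ${\varpi\in\C_v}$ with ${|\varpi|_v=r}$. Then ${\varpi^{-p}\phi(\varpi U)}$ has integral coefficients, and its reduction is ${U^p(c'+c''U^{q_v})}$ with ${c'c''\ne0}$. Consequently~$\phi$ has a set~$Z_v$ of exactly~$q_v$ roots of absolute value~$r$, and each ${\beta\in Z_v}$ is at distance exactly~$r$ from every other root. The discs
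$$
D_\beta=\{\gamma\in\C_v:|\gamma-\beta|_v<r\}\qquad(\beta\in Z_v)
$$
are therefore disjoint, and
\begin{equation}
\label{eleaf}
|\phi(\gamma)|_v=p^{-1}r^{k-1}|\gamma-\beta|_v=r^{p-1}|\gamma-\beta|_v\qquad(\gamma\in D_\beta).
\end{equation}

For ${Q\in\C_v[U]}$ let $|Q|_*$ be its supremum on the disc ${|U|_v\le r}$, and $|Q|_\beta$ its supremum on the disc ${|U-\beta|_v\le r^{1-p}}$. Both are multiplicative. Since ${\phi(\beta)=0}$ and ${|\phi|_\beta=1}$, we have ${|\phi-z|_\beta=\max\{1,|z|_v\}}$ for all ${z\in\C_v}$. Thus $|\cdot|_\beta$ is an element~$\xi_\beta$ of~$\Xi_v$, and different~$\beta$ give different elements.

For ${Q\ne0}$, let $n_\beta(Q)$ be the number of roots of~$Q$ in~$D_\beta$, and let $\lambda_\beta(Q)$ be the sum of ${\log^+|\phi(\gamma)|_v}$ over these roots~$\gamma$. Then
\begin{equation}
\label{ejensen}
\log|Q|_*-\log|Q|_\beta=n_\beta(Q)\tau_v-\lambda_\beta(Q).
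\end{equation}
It suffices to check this for ${Q=U-\gamma}$. If ${\gamma\notin D_\beta}$, then both sides vanish. If ${\gamma\in D_\beta}$, then ${|Q|_*=r}$, and~(\ref{eleaf}) gives ${|Q|_\beta=r^{1-p}\max\{1,|\phi(\gamma)|_v\}}$.

\subsection{The Polynomial~$F$}

For a set~$I$ of non-zero roots of~$\phi$ put
$$
\nu_v(I)=\#(Z_v\cap I)\cdot\#(Z_v\setminus I).
$$
The mean of $\nu_v(I)$ over all such sets is ${q_v(q_v-1)/4\ge q_v^2/8}$. Hence we can fix~$I$ such that
\begin{equation}
\label{echoice}
\sum_{v\in\mathcal V}d_v\,\frac{\tau_v\,\nu_v(I)}{q_v}\ge\frac18\sum_{k/2<p\le k-2}p\log p .
\end{equation}
In particular,~$I$ is not empty. We take ${F=\prod_{\beta\in I}(U-\beta)}$. The covering~(\ref{edouble}) is then unramified outside $\{0,1,\infty\}$.

\subsection{The Parity Argument}

Let~$f$ be a plane model of this covering, and keep the notation of Section~\ref{sdouble}. Choose a root of unity~$\zeta$ such that ${A=A_2\zeta^2+A_1\zeta+A_0}$ satisfies
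$$
|A|_\beta=\max_i|A_i|_\beta\qquad(v\in\mathcal V,\ \beta\in Z_v).
$$
For each of the finitely many pairs $(v,\beta)$, this excludes at most two residue classes of~$\zeta$ in~$\C_v$. So any~$\zeta$ of sufficiently large prime order will do, together with all its conjugates. We enlarge~$\E$ to contain~$\zeta$ and the roots of~$A$ and~$\Delta$. Since ${A^\phi(X)=f(X,\zeta)}$, formula~(\ref{emahler}) gives
\begin{equation}
\label{eA}
\sum_{A(\gamma)=0}\height\bigl(\phi(\gamma)\bigr)\le\height_1(f).
\end{equation}
For ${v\in\mathcal V}$ and ${\beta\in Z_v}$ put
$$
\theta_{v,\beta}=\delta(\xi_\beta)+\lambda_\beta(\Delta)+2\lambda_\beta(A).
$$
All three terms are non-negative. As the discs~$D_\beta$ are disjoint, Lemma~\ref{ldouble} and~(\ref{eA}) imply
\begin{equation}
\label{etheta}
\sum_{v\in\mathcal V}d_v\sum_{\beta\in Z_v}\theta_{v,\beta}\le4\height_1(f)+k\log4 .
\end{equation}

On the other hand, fix ${v\in\mathcal V}$. By~(\ref{ejensen}), for every ${\beta\in Z_v}$ we have
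$$
2\log|A|_*-\log|\Delta|_*=\bigl(2n_\beta(A)-n_\beta(\Delta)\bigr)\tau_v+\delta(\xi_\beta)+\lambda_\beta(\Delta)-2\lambda_\beta(A).
$$
The left-hand side does not depend on~$\beta$. Since ${\Delta=FG^2}$, the number $n_\beta(\Delta)$ is odd if and only if ${\beta\in I}$. So the left-hand side lies within $\theta_{v,\beta}$ of an odd multiple of~$\tau_v$ when ${\beta\in I}$, and within $\theta_{v,\beta}$ of an even multiple when ${\beta\notin I}$. It follows that
$$
\theta_{v,\beta}+\theta_{v,\beta'}\ge\tau_v\qquad(\beta\in Z_v\cap I,\ \beta'\in Z_v\setminus I).
$$
There are $\nu_v(I)$ such pairs, and each root occurs in at most~$q_v$ of them. Hence
$$
\sum_{\beta\in Z_v}\theta_{v,\beta}\ge\frac{\tau_v\,\nu_v(I)}{q_v}.
$$
Together with~(\ref{echoice}) and~(\ref{etheta}), this proves Proposition~\ref{pbelyi}. \qed

\section{Proof of Theorem~\ref{topt}}
\label{sopt}

For a covering of degree~$n$ with at most~$\mu$ branch points, (\ref{erh}) gives ${2(g+n)-2\le\mu(n-1)}$, so that ${g+n\le\mu n/2}$. Hence ${\Theta\le n(\mu h+n)}$ when ${h\ge1}$. The model of Theorem~\ref{tsmall} has size at most
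$$
18\Theta+\log(\mu n)\le19\,n(\mu h+n).
$$
This expression increases with~$n$, so the upper bound follows.

By the Prime Number Theorem, the sum in Proposition~\ref{pbelyi} is asymptotic to $3k^2/8$. In view of~(\ref{ehone}), all plane models of the covering constructed there have size at least ${\bigl(3/1024+o(1)\bigr)(2k)^2}$. This proves the last assertion of the theorem.

Now put ${k=\lfloor n/2\rfloor\ge n/3}$. By what we just proved, ${\Psi(n,\mu,h)\ge k^2/100}$ for large~$n$. Also ${\Psi(n,\mu,h)\ge\log2}$ for all~$n$, because every plane model has ${\deg_Xf\ge1}$. Hence there is an absolute constant ${c_1>0}$ such that
\begin{equation}
\label{elowone}
\Psi(n,\mu,h)\ge c_1n^2 .
\end{equation}

Finally, choose ${\mu-2}$ distinct rational powers of~$2$ with heights between $h/2$ and~$h$. Corollary~\ref{ckummer} and~(\ref{ehone}) give
$$
\Psi(n,\mu,h)\ge\frac k4(\mu-2)h-k\log2-\log(2k+1)\ge\frac{n\mu h}{36}-n^2 .
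$$
Combining this with~(\ref{elowone}), we obtain the lower bound of Theorem~\ref{topt}. \qed

\section{On the Work of Javanpeykar}
\label{sjav}

Javanpeykar~\cite{Ja14} treats coverings with three branch points by finding a point of small Arakelov height on~$\CC$. At the finite places he uses an inequality of Lenstra for the different. Our bound for~$a_\Gamma$ in Lemma~\ref{lfin} is the form which that inequality takes on a semistable model. At the infinite places he uses Merkl's estimates for Green functions, which we avoid by means of Lemmas~\ref{lmaxinf} and~\ref{lphi}.

He then reduces an arbitrary branch set to three points by an effective version of Belyi's theorem. For the Faltings height this gives the bound
$$
13\cdot10^6\,g\,n^5\,(4\nu e^h)^{45\nu^32^{\nu-2}\nu!},
$$
where~$\nu$ is the number of elements in the Galois orbit of~$\Mu$. We make no such reduction, and this is why our estimates are linear in~$h$ and do not involve $[\K:\Q]$. The same gain applies to the Faltings height. Indeed, the restriction of~$\Phi$ to the first~$g$ coordinates of~$T$ is a bijection of norm at most~$1$, so that
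$$
\adeg\EE\le\rho(P_1)+\cdots+\rho(P_g)\le\frac{5g\,\Theta}n .
$$

\end{document}
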